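# On the homology of Severi varieties and Hurwitz spaces of large degree

Claude

*Autonomous unpublished manuscript*

**Keywords.** Discriminant, simplicial resolution, weight filtration, homological stability, Severi variety, Hurwitz space.

**Abstract.** We prove that the homology of Severi varieties and of Hurwitz spaces stabilizes when the genus is fixed and the degree tends to infinity. For the classical spaces, every rational Betti number is eventually constant. For their based versions, the integral homology stabilizes in an explicit linear range. The first result follows from a general theorem on complements of discriminants defined by linear conditions of bounded length, which may involve several points at once. This theorem requires no estimate of codimensions. It also applies to Lefschetz pencils on any projective manifold.

## 0. Introduction

### 0.1. History of the subject

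The *Hurwitz space* $\mathrm{Hur}_{d,g}$, $d\ge3$, parametrizes the maps $f:C\to\mathbb P^1$ of degree $d$ with $2d+2g-2$ distinct branch points, where $C$ is a smooth connected projective curve of genus $g$. The *Severi variety* $V_{d,g}$ parametrizes the irreducible plane curves of degree $d$ and geometric genus $g$ whose only singularities are nodes. Both are smooth varieties, see [HM]. The first is connected by the classical theorem of Clebsch and Hurwitz, the second by a theorem of Harris [H].

For fixed $d$ and $g\to\infty$, homological stability for Hurwitz spaces was conjectured by Ellenberg, Venkatesh and Westerland [EVW] and proved by Landesman and Levy [LL]. For curves with a fixed number of nodes and growing degree, Vakil and Wood [VW] studied stabilization in the Grothendieck ring of varieties. We consider the remaining natural direction.

**Question 0.1.1.** *Fix $g$ and $k$. Is the $k$-th homology of $\mathrm{Hur}_{d,g}$, and that of $V_{d,g}$, independent of $d$ for large $d$?* □

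In this direction the monodromy group of the cover changes with $d$, and the number of nodes grows quadratically. The work known to us concerns low-degree homology and Picard groups, see [DHa], [DE], [M].

The space of *all* maps of degree $d$ from a curve to $\mathbb P^r$ is well understood, by Segal [S] and, for a varying curve, by Ayala [Ay]. Our spaces are complements of discriminants in it. Such complements are studied, following Arnold [A] and Vassiliev [V], by means of simplicial resolutions. For discriminants in ample linear systems, stability theorems were proved by Tommasi [Tom], Aumonier [Au] and Das–Howe [DHo]; see also [DT].

The forbidden conditions in those theorems are imposed at one point of the source at a time. Here they compare several points: two critical points with the same value, two tangent branches, three branches through a point. For polynomials in one variable, the discriminant of this kind was studied by Nekrasov [N].

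### 0.2. Contents. Main results

In Section 1 we consider discriminants defined by arbitrary families of linear conditions of bounded length. We construct a truncated simplicial resolution whose data do not depend on the degree, and we show that the differentials of its weight complex are polynomials in the degree. This gives a general stability theorem (Theorem 1.1.3).

In Section 2 we deduce a positive answer to Question 0.1.1 over $\mathbb Q$.

**Theorem 2.3.1.** *For all $g,k\ge0$, the Betti numbers $b_k(\mathrm{Hur}_{d,g})$ and $b_k(V_{d,g})$ are independent of $d$ for $d$ sufficiently large.* □

Section 3 treats integral coefficients. Let $\mathrm{Hur}^*_{d,g}$ be the space of covers in $\mathrm{Hur}_{d,g}$ which are unbranched over $\infty$, with one point over $\infty$ marked. Fix a line in $\mathbb P^2$ and a point on it. Let $V^*_{d,g}\subset V_{d,g}$ consist of the curves which pass through this point and meet this line in $d$ distinct points.

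**Theorem 3.5.1.** *If $d\ge 2g+60(k+4)$, then*
$$H_k(\mathrm{Hur}^*_{d,g};\mathbb Z)\cong H_k(\mathrm{Hur}^*_{d+1,g};\mathbb Z),\qquad H_k(V^*_{d,g};\mathbb Z)\cong H_k(V^*_{d+1,g};\mathbb Z).\quad\square$$

We do not compute the stable groups, and the proof of Theorem 2.3.1 gives no explicit bound on $d$. The constant $60$ is not optimized.

The weight complex used in Section 1 is that of Deligne [D2] and Gillet–Soulé [GS]. The resolution used in Section 3 is the sheaf form of Vassiliev's resolution, as in [DHo]. The idea of comparing two spaces of sections through their jets is also Vassiliev's.

### 0.3. Notation

All varieties are complex. We write

- $b_k(X)=\dim H^k(X;\mathbb Q)$, and $H^*_c$ for cohomology with compact supports;
- $a\gg0$, for $a\in\mathbb Z^m$, if all coordinates of $a$ are sufficiently large;
- $|D|$ for the support of a divisor $D$, and $|\sigma|$ for the union of the supports of a set $\sigma$ of divisors;
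- $r$ for the dimension of the target, so that $r=1$ for covers and $r=2$ for plane curves.

## 1. Discriminants defined by conditions of finite length

### 1.1. Conditions and discriminants

Let $\mathbf P=\mathbb P^{N_1}\times\dots\times\mathbb P^{N_m}$, and let $B$ be a smooth connected projective variety. Let $F$ be a coherent sheaf on $\mathbf P\times B$, flat over $B$, whose fibres $F_b$ have supports of positive dimension.

For $a\gg0$ the spaces $H^0(F_b(a))$ form a vector bundle over $B$, whose rank $\rho(a)$ tends to infinity. Denote by $P_a\to B$ the bundle of lines in it.

**Definition 1.1.1.** A *condition* over $b\in B$ is a subsheaf $K\subset F_b$ of finite colength. The case $K=F_b$ is allowed. A section of $F_b(a)$ *satisfies* $K$ if it belongs to $H^0(K(a))$. □

The conditions of colength at most $l$ are the points of a projective $B$-scheme $\mathrm{Quot}^{\le l}$. For a constructible subset $E\subset\mathrm{Quot}^{\le l}$, define the *discriminant* $\Sigma_a(E)\subset P_a$ as the set of points satisfying at least one condition from $E$.

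By Serre vanishing in families, for $a\gg0$ all the sheaves $K(a)$ with $K\in\mathrm{Quot}^{\le l}$ have no higher cohomology. The spaces $H^0(K(a))$ then form a vector bundle on each component of $\mathrm{Quot}^{\le l}$. It follows that
$$\Sigma_a(\overline E)=\overline{\Sigma_a(E)}\qquad(a\gg0).\tag{1.1.2}$$

**Theorem 1.1.3.** *Let $E\subset\mathrm{Quot}^{\le l}$ be closed, and let $k\ge0$. There is a non-zero polynomial $\varphi\in\mathbb Q[a_1,\dots,a_m]$ such that $b_k(P_a\setminus\Sigma_a(E))$ takes the same value for all $a\gg0$ with $\varphi(a)\ne0$. In particular, for $m=1$ this number is eventually constant.* □

The proof occupies Sections 1.2 and 1.3.

### 1.2. A resolution which does not depend on the degree

A *family* is a pair $(S,K)$ of the following kind. Here $S$ is a finite disjoint union of smooth projective varieties with a map to $B$, and $K\subset F_S$ is a subsheaf such that $F_S/K$ is flat over $S$ with fibres of finite length. A *morphism* $(S,K)\to(S',K')$ is a $B$-morphism $\psi:S\to S'$ such that $K\subset\psi^*K'$ inside $F_S$.

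For $a\gg0$ put
$$P_a(S,K)=\{(u,[s])\in S\times_BP_a:\ s\in H^0(K_u(a))\}.$$
This is a projective bundle over each component of $S$, so it is smooth and projective. It is functorial in $(S,K)$, and $P_a(B,F)=P_a$.

**Lemma 1.2.1.** *Let $T$ be a projective $B$-scheme. Let $K^0,\dots,K^q\subset F_T$ have flat quotients with fibres of finite length. Then there exist a family $(S,K)$ and a $B$-morphism $\psi:S\to T$ such that*

1. *$K\subset\psi^*K^i$ for all $i$;*
2. *every point $t\in T$ is the image of a point $u\in S$ with $K_u=\bigcap_iK^i_t$.* □

**Proof of Lemma 1.2.1:** We use Noetherian induction on $T$, which we may assume reduced. Choose an irreducible non-empty open subset $T_0$ over which the cokernel of $F_T\to\bigoplus_iF_T/K^i$ is flat. Over $T_0$ the kernel of this map has flat quotient, and its fibres are the sheaves $\bigcap_iK^i_t$. It therefore defines a map from $T_0$ to a Quot scheme.

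Let $S$ be a resolution of the closure of the graph of this map, and let $K$ be the pull-back of the universal subsheaf. Property 2 holds over $T_0$. The map $K\to F_S/\psi^*K^i$ vanishes over a dense open subset of $S$, and its target is flat over $S$. Hence it vanishes, which is property 1.

It remains to add the family given by the induction hypothesis for $T\setminus T_0$. □

**Proposition 1.2.2.** *Let $E$ be closed. For every $q$ there is a $q$-truncated split simplicial family $(S_\bullet,K_\bullet)$ such that, for all $a\gg0$, the varieties $Y_n=P_a(S_n,K_n)$ form a $q$-truncated proper hypercovering of $\Sigma_a(E)$.* □

**Proof of Proposition 1.2.2:** Let $S_0$ be the disjoint union of resolutions of the components of $E$, with the universal subsheaf $K_0$. Then $Y_0\to\Sigma_a(E)$ is surjective.

Suppose the terms up to $n$ are constructed. Let $T$ be the $(n+1)$-st term of the coskeleton of $S_\bullet$ over $B$. Its points are the tuples $(u_0,\dots,u_{n+1})$ of points of $S_n$, lying over one point of $B$, which satisfy the face identities. Let $K^i$ be the pull-back of $K_n$ by the $i$-th projection.

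A point of the $(n+1)$-st term of the coskeleton of $Y_\bullet$ over $\Sigma_a(E)$ consists of a point $t\in T$ and a point $[s]\in P_a$ satisfying all the conditions $K^i_t$. Apply Lemma 1.2.1 to $T$. By property 1, the family $(S,K)$ has $n+2$ morphisms to $(S_n,K_n)$ satisfying the face identities. By property 2, the variety $P_a(S,K)$ maps onto this term of the coskeleton.

We take $(S,K)$ as the non-degenerate part of $(S_{n+1},K_{n+1})$, and we add the degenerate copies of the earlier terms as in [D2, 6.2]. Only finitely many families occur, so one lower bound on $a$ serves for all of them. □

### 1.3. The weight complex

Put $U_a=P_a\setminus\Sigma_a(E)$ and $\omega=\dim P_a$. Fix $k$ and apply Proposition 1.2.2 with $q=k$. For each $a\gg0$, extend $Y_\bullet$ to a full hypercovering by smooth projective varieties.

The spectral sequence of this hypercovering for $H^*(P_a,\Sigma_a(E);\mathbb Q)=H_c^*(U_a;\mathbb Q)$ degenerates at the second term and gives the weight filtration [D2, §8]. By Poincaré duality on $U_a$, the space $\mathrm{gr}^W_vH^k(U_a;\mathbb Q)$ is then the homology in position $v-k$ of the complex
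$$H_{2\omega-v}(P_a)\leftarrow H_{2\omega-v}(Y_0)\leftarrow H_{2\omega-v}(Y_1)\leftarrow\cdots.\tag{1.3.1}$$
The coefficients are rational, $P_a$ is in position $0$, and the differentials are alternating sums of face maps.

Since $U_a$ is smooth, the only weights that occur in $H^k(U_a)$ are $k\le v\le2k$. Consequently **only the terms $P_a,Y_0,\dots,Y_k$ are needed to compute $b_k(U_a)$.** This is why no estimate of codimensions is required.

**Lemma 1.3.2.** *Fix $v$ and a morphism of families $\psi:(S,K)\to(S',K')$. For $a\gg0$, the source and the target of*
$$H_{2\omega-v}(P_a(S,K))\to H_{2\omega-v}(P_a(S',K'))$$
*are canonically identified with vector spaces independent of $a$. The matrix entries of this map are polynomials in $a$.* □

**Proof of Lemma 1.3.2:** We may assume $S$ and $S'$ connected. Let $\lambda$ be the colength of $K$, and put $c=\dim B-\dim S+\lambda$. Then $\dim P_a(S,K)=\omega-c$, so
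$$H_{2\omega-v}(P_a(S,K))=H^{v-2c}(P_a(S,K)).$$

Let $h$ be the pull-back of $c_1(\mathcal O_{P_a}(1))$. The cohomology ring of $P_a(S,K)$ is the quotient of $H^*(S)[h]$ by one relation of degree $2(\rho(a)-\lambda)$. For $a\gg0$ our space is therefore the part of degree $v-2c$ of $H^*(S)[h]$. It does not depend on $a$. The same holds for $(S',K')$.

Factor the map as
$$P_a(S,K)\hookrightarrow P_a(S,\psi^*K')\to P_a(S',K').$$
The sheaf $M=\psi^*K'/K$ is flat over $S$, with fibres of some finite length $e$. The direct image $R_a$ of $M(a)$ on $S$ is a vector bundle of rank $e$. The first arrow is the inclusion of the zero locus of a transversal section of $R_a\otimes\mathcal O(1)$. The second arrow is a base change of $\psi$. By the projection formula, the map on homology is
$$\xi h^i\longmapsto\sum_{j=0}^e\psi_*\big(\xi\,c_j(R_a)\big)\,h^{i+e-j},\qquad\xi\in H^*(S).\tag{1.3.3}$$

Let $h_1,\dots,h_m$ be the hyperplane classes of $\mathbf P$. The Grothendieck–Riemann–Roch theorem for the projection $\mathbf P\times S\to S$ gives
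$$\mathrm{ch}(R_a)=\mathrm{pr}_*\big(\mathrm{ch}(M)\,\exp(\textstyle\sum a_ih_i)\,\mathrm{td}(\mathbf P)\big).$$
This is a polynomial in $a$. Hence so are the classes $c_j(R_a)$, and so is (1.3.3). □

**Proof of Theorem 1.1.3:** For $k\le v\le2k$, consider the positions $0,\dots,k+1$ of (1.3.1). By Lemma 1.3.2 they are fixed finite-dimensional spaces, joined by finitely many matrices with entries in $\mathbb Q[a]$. In each matrix choose a non-zero minor of maximal size, and let $\varphi$ be the product of these minors. Where $\varphi(a)\ne0$, all the ranks take their generic values. Hence all the numbers $\dim\mathrm{gr}^W_vH^k(U_a)$ are constant there. □

### 1.4. Example: Lefschetz pencils

Let $X\subset\mathbb P^N$ be a smooth connected projective variety of positive dimension. Let $\mathrm{Lef}_d$ be the open set of pairs $s=(s_0,s_1)$ of sections of $\mathcal O_X(d)$, up to a common scalar, that form a Lefschetz pencil. This means that each singular member has a single singular point, which is non-degenerate and lies outside the base locus.

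**Corollary 1.4.1.** *For every $k$, the number $b_k(\mathrm{Lef}_d)$ is eventually constant.* □

**Proof of Corollary 1.4.1:** Take for $B$ a point, and put $F=\mathcal O_X^{\,2}$. A pair is not Lefschetz exactly when some non-trivial linear combination $\lambda(s)$ is singular

- at two distinct points, or
- at a point where its Hessian annihilates a non-zero vector, or
- at a point where $s$ vanishes.

Once $\lambda$, the points and the vector are fixed, each of these is a condition of bounded colength. These conditions form a constructible set $E$ independent of $d$. The set $\Sigma_d(E)$ is closed, so by (1.1.2) we may replace $E$ by $\overline E$ and apply Theorem 1.1.3. □

## 2. Rational stability for Hurwitz spaces and Severi varieties

### 2.1. Generic maps

Let $L$ be a line bundle of positive degree on a smooth connected projective curve $C$, and let $s=(s_0,\dots,s_r)\in H^0(L)\otimes\mathbb C^{r+1}$. If $s$ has no base point, it defines a map $f:C\to\mathbb P^r$.

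Let $D$ be an effective divisor, and let $y\in\mathbb P^r$ correspond to the line $\ell_y\subset\mathbb C^{r+1}$. We write $s(D)\subset y$ if the image of $s$ in $L\otimes(\mathbb C^{r+1}/\ell_y)$ vanishes on $D$.

#### 2.1.1. The case of covers

For $r=1$ we call $s$ *generic* if it has no base point and $f$ is simply branched. We call $D$ *bad* for $s$ if

- $D=3x$ or $D=2x+2x'$, where $x=x'$ is allowed, and $s(D)\subset y$ for some $y$.

#### 2.1.2. The case of plane curves

For $r=2$ we call $s$ *generic* if it has no base point and $f$ is birational onto a nodal curve. We call $D$ *bad* for $s$ in each of the following cases:

- $D=2x$ and $s(D)\subset y$ for some $y$ (a *cusp*);
- $\deg D=3$ and $s(D)\subset y$ for some $y$ (a *triple point*);
- $D=2D'$ with $\deg D'=2$, $s(D')\subset y$ for some $y$, and $\lambda(s)$ vanishes on $D$ for some non-zero linear form $\lambda$ vanishing at $y$ (a *tangency*).

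If the divisor $D$ in the second case, or $D'$ in the third, is not reduced, then $s$ has a cusp.

**Lemma 2.1.3.** *In both cases, $s$ is generic if and only if it has no base point and no bad divisor. Genericity is an open property in families.* □

**Proof of Lemma 2.1.3:** For $r=1$ the first statement is the definition of simple branching. For $r=2$, the absence of base points and bad divisors means that $f$ is an immersion, that each point has at most two preimages, and that two branches through a point are transversal. This is equivalent to genericity.

The absence of base points is an open property. The branch divisor (for $r=1$) and the image cycle $f_*[C]$ (for $r=2$) vary continuously. Reduced divisors, respectively reduced nodal curves, form open sets. □

From now on $Z_d$ denotes $\mathrm{Hur}_{d,g}$ if $r=1$ and $V_{d,g}$ if $r=2$. In both cases $Z_d$ is the fine moduli space of generic maps of degree $d$ from curves of genus $g$. For $r=2$ this identification is given by simultaneous normalization, see [HM]. Let $\mathcal C_d\to Z_d$ be the universal smooth curve, and let $\mathcal C^n_d$ be its $n$-th fibre power.

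### 2.2. Curves with marked points

**Proposition 2.2.1.** *For $n\ge1$ and $k\ge0$, the number $b_k(\mathcal C^n_d)$ is eventually constant.* □

**Proof of Proposition 2.2.1:** Let $\mathfrak B$ be the smooth connected stack of tuples $(C,x_1,\dots,x_n,L)$. Here $C$ has genus $g$, the points need not be distinct, and $L$ is a line bundle of degree $0$ trivialized at $x_1$. Then $\mathcal C^n_d$ is the space of pairs consisting of a point of $\mathfrak B$ and a generic element
$$[s]\in\mathbb P\big(H^0(L(dx_1))\otimes\mathbb C^{r+1}\big).$$

*We first replace $\mathfrak B$ by a variety*, following Totaro [Tot]. Put $\mu=2g+1$. The line bundle $\mathcal O(\mu x_1)$ is very ample and has $g+2$ independent sections. Let $B^\circ\to\mathfrak B$ be the bundle of surjections $\mathbb C^M\to H^0(\mathcal O(\mu x_1))$.

A point of $B^\circ$ determines an embedding $C\subset\mathbb P^{M-1}$. Thus $B^\circ$ is obtained from a locally closed subscheme of a Hilbert scheme of pointed curves by forming a $\mathbb C^*$-torsor, fibre powers of the curve, and a relative Jacobian. It is therefore a smooth connected quasi-projective variety.

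The space $\mathcal C^n_d\times_{\mathfrak B}B^\circ$ is the complement of a closed subset of codimension $M-g-1$ in a vector bundle over $\mathcal C^n_d$. Fix $M\ge g+k+2$. Then it has the same $b_k$ as $\mathcal C^n_d$, for all $d$.

*Next we compactify.* Since $B^\circ$ is quasi-projective, the universal curve embeds in $\mathbb P^{N_1}\times\mathbb P^{N_2}\times B^\circ$ so that the two bundles $\mathcal O(1)$ restrict to $\mathcal O(\mu x_1)$ and $\mathcal O((\mu+1)x_1)$, up to line bundles coming from $B^\circ$. Such twists do not change the associated projective bundles.

Up to the same kind of twist, the universal sheaf $L\otimes\mathbb C^{r+1}$ is a quotient of a sum of copies of $\mathcal O(-c,-c)$, for some $c$. This gives a map from $B^\circ$ to a projective Quot scheme. Take the closure of its graph over a projective compactification of $B^\circ$, and resolve the singularities outside $B^\circ$. We obtain a smooth projective variety $B\supset B^\circ$ and a flat extension $F$ of the universal sheaf.

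*Now we describe the discriminant.* Having a given base point is a condition in the sense of Definition 1.1.1. So is having a given bad divisor, once $y$ and $\lambda$ are fixed. These conditions have colength at most $6$, and they form a constructible set $E^\circ$ over $B^\circ$, independent of $d$. Let $E$ be the union of $\overline{E^\circ}$ and of the conditions $K=F_b$ for $b\notin B^\circ$. This set is closed. By Lemma 2.1.3 and (1.1.2), for $a\gg0$ we have
$$P_a\setminus\Sigma_a(E)=\mathcal C^n_d\times_{\mathfrak B}B^\circ,\qquad d=\mu a_1+(\mu+1)a_2 .$$

Let $\varphi$ be the polynomial of Theorem 1.1.3. It vanishes identically on only finitely many of the parallel lines $\mu a_1+(\mu+1)a_2=d$. On each of the others it has at most $\deg\varphi$ zeros. The number of integer points with $a\gg0$ on such a line tends to infinity with $d$. So every large $d$ is represented by some $a\gg0$ with $\varphi(a)\ne0$, and the proposition follows. □

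### 2.3. Forgetting the marked points

**Theorem 2.3.1.** *For all $g,k\ge0$, the Betti numbers $b_k(\mathrm{Hur}_{d,g})$ and $b_k(V_{d,g})$ are independent of $d$ for $d$ sufficiently large.* □

**Proof of Theorem 2.3.1:** Let $\mathcal R$ be the Grothendieck ring of rational local systems on $Z_d$ with respect to direct sum and tensor product. Define a $\mathbb Z[t]$-linear map $p:\mathcal R[t]\to\mathbb Z[t]$ by
$$p(W)=\sum_i\dim H^i(Z_d;W)\,t^i .$$
Let $V$ be the local system of first cohomology groups of the fibres of $\mathcal C_d\to Z_d$, and put $\Theta=1+tV+t^2$.

The Leray spectral sequence of a smooth projective morphism degenerates [D1]. Together with the Künneth formula, this shows that the Poincaré polynomial of $\mathcal C^n_d$ is $p(\Theta^n)$. Since $(1-\Theta)^{k+1}$ is divisible by $t^{k+1}$, we get
$$p(1)\equiv\sum_{n=1}^{k+1}(-1)^{n-1}\binom{k+1}{n}\,p(\Theta^n)\pmod{t^{k+1}}.\tag{2.3.2}$$
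The left side is the Poincaré polynomial of $Z_d$. The coefficient of $t^k$ on the right side is eventually constant by Proposition 2.2.1. □

## 3. Integral stability for the based spaces

### 3.1. Sections with prescribed poles

In $\mathbb P^r$ fix the hyperplane $H=\{s_0=0\}$ and the point $o=[0:\dots:0:1]\in H$. For $r=1$ both are the point $\infty$. For $r=2$ they are the line and the point used to define $V^*_{d,g}$. We write $Z_d^*$ for $\mathrm{Hur}^*_{d,g}$ or $V^*_{d,g}$.

In this section $B$ is the moduli space of tuples $(C,x_0,z,L,\tau)$, where

- $C$ has genus $g$, and $x_0\in C$;
- $z$ is a local coordinate at $x_0$, given modulo $z^3$;
- $L$ is a line bundle of degree $0$, and $\tau$ is a trivialization of $L$ at $x_0$, given modulo $z^2$.

These objects have no automorphisms, and $B$ is a smooth connected variety. Put $C^\circ=C\setminus x_0$. For a section of $L(px_0)$, the coefficients of $z^{-p}$ and $z^{-p+1}$ are well defined.

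For $p=(p_0,\dots,p_r)$ with all $p_i\ge2g$, let $A(p)\to B$ be the affine bundle of tuples $s=(s_0,\dots,s_r)$ with
$$s_i\in H^0(L(p_ix_0)),\qquad s_i=z^{-p_i}+\cdots.$$
Let $A(p,j)$ be defined in the same way, except that
$$s_j=\varepsilon z^{-p_j-1}+z^{-p_j}+\cdots,\qquad\varepsilon\in\mathbb C .$$

Let $e_j$ be the $j$-th unit vector. On $A(p+e_j)$, denote by $\varepsilon$ the coefficient of $z^{-p_j}$ in $s_j$. Then the fibre $\varepsilon=0$ of $A(p,j)$ is $A(p)$, and the fibres $\varepsilon=1$ of $A(p,j)$ and of $A(p+e_j)$ coincide. Calling this common fibre $A'$, we have inclusions
$$A(p)\subset A(p,j)\supset A'\subset A(p+e_j).\tag{3.1.1}$$
Each of them is the inclusion of a fibre of a function $\varepsilon$.

**Definition 3.1.2.** An *event* of $s$ is an effective divisor $D$ on $C^\circ$, assigned to one of the following three classes.

1. $D=x$, and $s_0(x)=s_1(x)=0$.
2. $D=2x$, and $s_0$ vanishes on $D$. For $r=2$ we also include every $D$ of degree $2$ with $s(D)\subset y$ for some $y\in H$.
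3. $D$ is bad for $s$ in the sense of Section 2.1. □

Each class is a closed condition on the pair $(s,D)$, because $y$ and $\lambda$ range over compact sets. An event has at most three points, and it depends only on the $3$-jets of $s$ at these points.

For any of the affine bundles $A$ above, let $A_i$ be the set of $s$ with no event of class $\le i$. Thus $A=A_0\supset A_1\supset A_2\supset A_3$. Put $U(A)=A_3$.

**Lemma 3.1.3.** *The space $Z^*_d$ is homotopy equivalent to $U(A(d-1,d))$ if $r=1$, and to $U(A(d-1,d-1,d))$ if $r=2$.* □

**Proof of Lemma 3.1.3:** An element of either space defines a map $f$ of degree $d$. This map sends $x_0$ to $o$ and is transversal to $H$ there. By Lemma 2.1.3, the absence of events says exactly that $f$ belongs to $Z^*_d$.

For $r=2$, the tangent line at $o$ is forced to be $s_0=s_1$. The shears $s_1\mapsto s_1+cs_0$ identify $V^*_{d,g}$ with the product of $\mathbb C$ and the subvariety of curves with this tangent line.

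Finally, $f$ determines $(L,s)$. The normalization of the leading coefficients determines $z$ modulo $z^2$ and $\tau$ modulo $z$. The two remaining coefficients of $z$ and $\tau$ are free, so the fibres are affine planes. □

We pass from $d$ to $d+1$ along the following paths. Each arrow has the form $p\to p+e_j$. For $r=1$ the path is
$$(d-1,d)\to(d-1,d+1)\to(d,d+1).\tag{3.1.4}$$
For $r=2$ it is
$$\begin{aligned}(d-1,d-1,d)&\leftarrow(d-2,d-1,d)\to(d-2,d-1,d+1)\\&\to(d-2,d,d+1)\to(d-1,d,d+1)\to(d,d,d+1).\end{aligned}\tag{3.1.5}$$
We call $A$ *admissible* if it is $A(p,j)$ or $A(p+e_j)$ for one of these arrows.

### 3.2. Events do not escape to the marked point

**Proposition 3.2.1.** *Let $A$ be admissible and let $i\in\{1,2,3\}$. The variety of pairs $(s,D)$, with $s\in A_{i-1}$ and $D$ an event of $s$ of class $i$, is proper over $A_{i-1}$. In particular, all the $A_i$ are open.* □

**Proof of Proposition 3.2.1:** Suppose not. Then there is a sequence in $A_{i-1}$ converging to some $s\in A_{i-1}$, with events of class $i$ one of whose points tends to $x_0$. After passing to a subsequence, each point of the event either tends to $x_0$ or converges in $C^\circ$. We call it *near* or *far* accordingly.

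Choose local coordinates and trivializations at $x_0$, holomorphically over $B$. Up to a common power of $z$, the members of the sequence have one of the forms listed in the two cases below. In these forms we omit unit factors, which converge uniformly to units on a fixed disc. The number $\delta$ tends to $0$. It is identically $0$ when the pole orders of the limit are those of the sequence.

In every form, $s_0$ or $s_1$ has no zero in the punctured disc. This settles the case $i=1$.

For $i\ge2$, the limit $s$ has no base point on $C^\circ$. So the maps $f$ converge on compact subsets of $C^\circ$, and the image of a far point does not tend to $o$ when $r=2$.

#### 3.2.2. The case of covers

The two forms of $(s_0:s_1)$ are
$$(z^2:z+\delta),\qquad(z(z+\delta):1).$$
The section $s_0$ has no multiple zero in the punctured disc. This settles $i=2$.

We claim that $\phi=s_0/s_1$ has at most one critical point in a small punctured disc, that this point is simple, and that its critical value tends to $0$. For the second form this follows from Rouché's theorem. For the first form, write $\phi=z^2u/(z+\delta)$ with $u$ a unit. The critical points in the punctured disc are zeros of
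$$z+2\delta+z(z+\delta)u'/u .$$
This function has a single zero in a small disc, and this zero equals $-2\delta(1+o(1))$. The corresponding value of $\phi$ is $O(\delta)$. This proves the claim.

So an event of class $3$ with a near point has the form $2x+2x'$ with $x'$ far, and its critical value tends to $\infty\in H$. In the limit, $s_0$ has a multiple zero on $C^\circ$. This contradicts $s\in A_2$.

#### 3.2.3. The case of plane curves

The five forms of $(s_0:s_1:s_2)$ are
$$\text{(a) }(z:z:1),\qquad\text{(b) }(z(z+\delta):z:1),\qquad\text{(c) }(z^2(z+\delta):z:1),$$
$$\text{(d) }(z^3:z(z+\delta):1),\qquad\text{(e) }(z^3:z^2:z+\delta).$$

*Forms (a)–(d).* The image of a near point tends to $o$. All points of an event have the same image, so all points of our event are near. Since $s_0$ has at most one zero in the punctured disc, counted with multiplicity, the event is not of class $2$.

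In forms (a)–(c) the function $s_1/s_2$ is univalent on a small disc. So the event is not of class $3$ either.

In form (d), choose a coordinate $w$ with $s_0/s_2=w^3$, and write
$$s_1/s_2=\eta(w)=c_1w+c_2w^2+\cdots=\eta_0(w^3)+w\,\eta_1(w^3)+w^2\eta_2(w^3).$$
Here $c_1\to0$, while $c_2$ has a non-zero limit. There is no cusp at $w\ne0$. A triple point would force $\eta_1=\eta_2=0$ at a small value of $w^3$, which is impossible because $\eta_2(0)=c_2$. A tangency would give a multiple zero of
$$\frac{\eta(w)-\eta(\zeta w)}{w}=(1-\zeta)c_1+(1-\zeta^2)c_2w+\cdots,$$
where $\zeta$ is a primitive cube root of unity. But by Rouché's theorem this function has exactly one zero in a small disc, counted with multiplicity.

*Form (e).* Here $s_0$ has no zero in the punctured disc, so only $i=3$ needs attention. Put $\alpha=s_0/s_1$ and $\beta=s_2/s_1$.

The function $\alpha$ is $z$ times a unit, so it is univalent on a small disc. Hence the event has exactly one near point $x$, the map $f$ is an immersion at $x$, and the event also has a far point. After passing to a subsequence, the image of $x$ tends to a point $y\in H$. Because of the far point, $y\ne o$.

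If the event is a triple point, its far part converges to a divisor $D'$ of degree $2$ with $s(D')\subset y$. This is an event of class $2$, a contradiction.

Suppose the event is a tangency. Since $y\ne o$, the values of $\beta=(z+\delta)z^{-2}u$ at $x$ are bounded, $u$ being a unit. Therefore, at $x$,
$$\frac{d\beta}{dz}=\frac u{z^2}-\frac{2\beta}z+\beta\,\frac{u'}u\longrightarrow\infty,$$
whereas $d\alpha/dz$ stays bounded. So the tangent line at $x$ tends to $H$. In the limit, $s_0$ has a multiple zero at the far point. This is again an event of class $2$, a contradiction. □

### 3.3. Chains of events

Let $\mathrm{Conf}_n\to B$ be the space of $n$-element subsets $P\subset C^\circ$. Let $J_n\to\mathrm{Conf}_n$ be the vector bundle of $3$-jets of sections of $L\otimes\mathbb C^{r+1}$ at the points of $P$. It makes sense to speak of the events of a jet, meaning those supported in $P$.

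**Definition 3.3.1.** A *chain* of a jet is a sequence of its events with the following properties:

- their supports cover $P$;
- each of them has a point outside the supports of the preceding ones;
- no point of those of class $2$ or $3$ is an event of class $1$.

Let $J_n^k\subset J_n$ be the constructible set of jets having a chain of length at least $k$. □

**Lemma 3.3.2.** *The codimension of $J^k_n$ in $J_n$ is at least $n+\max(k,n/3)$.* □

**Proof of Lemma 3.3.2:** Every chain has length at least $n/3$. So it suffices to show that, for fixed $P$, a given chain of length $k$ imposes at least $n+k$ conditions.

Join two points if they belong to the same event of the chain. Different connected components give independent conditions. An event of class $1$ is a component by itself, and it imposes $2=1+1$ conditions.

Consider another component, with $m$ points and $k'$ events. Let the first of these events have $m_1$ points. Then $k'\le m-m_1+1$. At the points of the component $s\neq0$, so the jet of $f$ is defined and can be arbitrary. All $m$ points have the same image.

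For $r=1$, all the points are critical. Together with the equality of the values, this gives $2m-1$ conditions. If $m_1=1$ there is one more: either the second derivative vanishes or the value is $\infty$. The total is at least $2m+1-m_1$.

For $r=2$, the equality of the images gives $2m-2$ conditions. The first event gives at least $3-m_1$ more. Indeed, a cusp or a multiple zero of $s_0$ gives two, and a tangency or a double point on $H$ gives one. The total is again at least $2m+1-m_1$.

In both cases $2m+1-m_1\ge m+k'$. We conclude by summing over the components. □

Let $P\subset P'$ be finite sets, let $\mathcal E$ be a finite set of events supported in $P'$, and let $G$ be an abelian group. The subsets $\sigma\subset\mathcal E$ with $P\cup|\sigma|=P'$ span a subcomplex $\mathsf C(P,\mathcal E;G)$ of the augmented cochain complex, with coefficients in $G$, of the simplex on $\mathcal E$. We place $\sigma$ in degree $\#\sigma$.

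**Lemma 3.3.3.** *Suppose that $H^m(\mathsf C(P,\mathcal E;G))\ne0$. Then no event of $\mathcal E$ is supported in $P$. Moreover, there is a sequence of $m$ events of $\mathcal E$ which together with $P$ cover $P'$, each having a point outside $P$ and outside the preceding ones.* □

**Proof of Lemma 3.3.3:** If some $D\in\mathcal E$ is supported in $P$, then the complex is a cone with vertex $D$, and so it is acyclic. The statement is clear for empty $\mathcal E$. Otherwise choose $D\in\mathcal E$ and apply induction on $\#\mathcal E$ to the exact sequence
$$0\to\mathsf C(P\cup|D|,\mathcal E\setminus D;G)[-1]\to\mathsf C(P,\mathcal E;G)\to\mathsf C(P,\mathcal E\setminus D;G)\to0.\quad\square$$

### 3.4. Restriction to a fibre of $\varepsilon$

**Theorem 3.4.1.** *Let $A$ be $A(p,j)$ or $A(p+e_j)$ for an arrow of (3.1.4) or (3.1.5). Let $c\ge1$ be an integer, and suppose that $p_i\ge2g+60c$ for all $i$. Then for every $t\in\mathbb C$ the inclusion*
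$$U(A)\cap\varepsilon^{-1}(t)\hookrightarrow U(A)$$
*induces an isomorphism on $H_k(-;\mathbb Z)$ for $k\le c-3$.* □

Put $\omega=\dim A$. Over a point of $B$, the fibres of $\varepsilon$ are affine spaces over $\bigoplus_iH^0(L((p_i-1)x_0))$. By the Riemann–Roch theorem, they map onto the $3$-jets at any $n\le15c$ points of $C^\circ$. Thus, writing $j_n$ for the jet map,
$$(\varepsilon,j_n):A\times_B\mathrm{Conf}_n\to\mathbb C\times J_n\quad\text{is an affine bundle for }n\le15c.\tag{3.4.2}$$

Let $\Delta\subset\mathbb C$ be a closed ray or a closed half-plane. Note that $H^*_c(\Delta)=0$. For a locally closed subvariety $O\subset A$ and a constructible sheaf $\mathcal G$ of abelian groups on $J_n$, put
$$h^q(O,\mathcal G)=H^q_c\big(\{(s,P):\ s\in O,\ \varepsilon(s)\in\Delta\};\ j_n^*\mathcal G\big).$$

**Proposition 3.4.3.** *Let $0\le i\le3$ and $n\le15c$. Suppose that the stalks of $\mathcal G$ vanish outside $J^k_n$. Then $h^q(A_i,\mathcal G)=0$ whenever $q+k>2\omega-c$.* □

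**Proof of Proposition 3.4.3:** Put $\kappa=\max(k,n/3)$. By Lemma 3.3.2 and (3.4.2), the support of $j_n^*\mathcal G$ has complex dimension at most $\omega-\kappa$. Hence $h^q(O,\mathcal G)=0$ for $q>2\omega-2\kappa$. This gives the following observation.

$(*)$ *If $\kappa\ge c$, then $h^q(O,\mathcal G)=0$ for $q+k>2\omega-c$ and for every $O$.*

We argue by induction on $i$. For $i=0$, all the groups vanish by (3.4.2), the Künneth formula and $H^*_c(\Delta)=0$. Let $i\ge1$. By $(*)$ we may assume $n<3c$.

*Step 1: removing a small closed set.* Consider the set of $s\in A_{i-1}$ whose events of class $i$ cover at least $12c$ points. Let $X$ be its closure in $A_{i-1}$.

Each such $s$ has a chain on some set of $12c$, $12c+1$ or $12c+2$ points. By Lemma 3.3.2 and (3.4.2),
$$\dim X\le\omega-4c .$$
Put $O=A_{i-1}\setminus X$. Since $A_i$ is open, $A_i\subset O$.

We claim that the conclusion of the proposition holds with $O$ in place of $A_i$, for every sheaf $\mathcal G'$ on $J_{n'}$ with $n'\le15c$ whose stalks vanish outside $J^{k'}_{n'}$. By $(*)$ we may assume $n'<3c$ and $k'<c$. Consider the exact sequence
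$$h^{q-1}(X,\mathcal G')\to h^q(O,\mathcal G')\to h^q(A_{i-1},\mathcal G').$$
Let $q+k'>2\omega-c$. The last group vanishes by the induction hypothesis. The first vanishes because
$$q-1>2\omega-2c>2(\dim X+n').$$
This proves the claim.

*Step 2: the resolution.* Let $\nu:I\to O$ be the variety of pairs $(s,D)$ with $D$ an event of $s$ of class $i$. It is proper over $O$ by Proposition 3.2.1, and its fibres are finite by the choice of $O$. Exterior multiplication by the unit section defines a complex of sheaves on $O$:
$$\mathbb Z\to\nu_*\mathbb Z\to\Lambda^2\nu_*\mathbb Z\to\cdots.\tag{3.4.4}$$
Its stalk at $s$ is the augmented cochain complex of the simplex spanned by the events of $s$ of class $i$. This stalk is acyclic unless there are no such events. So (3.4.4) is a resolution of the constant sheaf on $A_i$, extended by zero.

Consequently $h^*(A_i,\mathcal G)$ is the compactly supported hypercohomology of the tensor product of $j_n^*\mathcal G$ with the pull-back of (3.4.4), taken over $\varepsilon^{-1}(\Delta)$.

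*Step 3: the filtration.* The term of degree $m$ of this tensor product is a direct image with compact supports. It comes from the variety of triples $(s,P,\sigma)$, where $\sigma$ is a set of $m$ events of $s$ of class $i$, and the sheaf on this variety is $\mathcal G$ twisted by the sign of $\sigma$.

Put $P'=P\cup|\sigma|$ and $n'=\#P'$. Then $n\le n'<n+12c<15c$. A lower bound on $n'$ defines an open subset of the variety of triples, and the differential does not decrease $n'$. We thus obtain a finite decreasing filtration by subcomplexes.

On the graded piece with a given $n'$, the differential only adds events supported in $P'$. These events depend only on the jet of $s$ at $P'$. The map $(s,P,\sigma)\mapsto(s,P')$ is finite on this piece. So the piece has the same compactly supported hypercohomology as $j_{n'}^*\mathcal G'$ over $O\cap\varepsilon^{-1}(\Delta)$, where $\mathcal G'$ is a bounded complex of constructible sheaves on $J_{n'}$. The stalk of $\mathcal G'$ at a jet on $P'$ is
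$$\bigoplus_{P\subset P',\ \#P=n}\mathsf C(P,\mathcal E;\mathcal G_P).$$
Here $\mathcal E$ is the set of events of class $i$ of this jet, and $\mathcal G_P$ is the stalk of $\mathcal G$ at its restriction to $P$.

If $i\ge2$, we replace $\mathcal G'$ by its restriction to the open set of jets without events of class $1$, extended by zero. This changes nothing over $O\subset A_1$.

*Step 4: conclusion.* Suppose that the cohomology sheaf $\mathcal H^m(\mathcal G')$ has a non-zero stalk at some jet. Then there is a subset $P\subset P'$ carrying a chain of length at least $k$. Lemma 3.3.3 continues this chain by $m$ events until it covers $P'$.

The third requirement of Definition 3.3.1 is satisfied. For $i\ge2$ this holds by the restriction made in Step 3. For $i=1$ it holds because, by Lemma 3.3.3, no point of $P$ is an event of class $1$.

So the stalks of $\mathcal H^m(\mathcal G')$ vanish outside $J^{k+m}_{n'}$. By Step 1,
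$$h^{q-m}(O,\mathcal H^m(\mathcal G'))=0\qquad\text{for }q+k>2\omega-c .$$
Thus every graded piece has zero hypercohomology in these degrees $q$, and so does the whole complex. □

**Proof of Theorem 3.4.1:** For a subset $\Gamma\subset\mathbb C$, write $U_\Gamma=U(A)\cap\varepsilon^{-1}(\Gamma)$. Apply Proposition 3.4.3 with $i=3$, $n=k=0$ and $\mathcal G=\mathbb Z$. It gives
$$H^q_c(U_\Delta;\mathbb Z)=0\qquad\text{for }q>2\omega-c .$$

The function $\varepsilon$ is a submersion. So $U_\Delta$ is an oriented manifold with boundary, of real dimension $2\omega-1$ if $\Delta$ is a ray and $2\omega$ if $\Delta$ is a half-plane. By Poincaré duality,
$$H_k(U_\Delta,\partial U_\Delta;\mathbb Z)=0\qquad\text{for }k\le c-2 .$$

Let $\Gamma$ be a real line through $t$. It is the union of two rays with end $t$, and $\mathbb C$ is the union of two half-planes with boundary $\Gamma$. By excision, both $H_k(U_\Gamma,U_{\{t\}})$ and $H_k(U(A),U_\Gamma)$ vanish for $k\le c-2$. Hence $H_k(U(A),U_{\{t\}})=0$ in this range, and the theorem follows. □

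### 3.5. The stability theorem

**Theorem 3.5.1.** *If $d\ge2g+60(k+4)$, then*
$$H_k(\mathrm{Hur}^*_{d,g};\mathbb Z)\cong H_k(\mathrm{Hur}^*_{d+1,g};\mathbb Z),\qquad H_k(V^*_{d,g};\mathbb Z)\cong H_k(V^*_{d+1,g};\mathbb Z).\quad\square$$

**Proof of Theorem 3.5.1:** Take $c=k+3$. All the pole orders in (3.1.4) and (3.1.5) are at least $d-2\ge2g+60c$. For each arrow $p\to p+e_j$, apply Theorem 3.4.1 to the three inclusions in (3.1.1). They give an isomorphism
$$H_k(U(A(p));\mathbb Z)\cong H_k(U(A(p+e_j));\mathbb Z).$$
By Lemma 3.1.3, the two ends of each path have the homotopy types of $Z^*_d$ and $Z^*_{d+1}$. □
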